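\documentclass{llncs}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title{A Polynomial Bound on the Chv\'atal Rank of Lattice-Free Polyhedra}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
Cook, Coullard and Tur\'an proved in 1987 that an infeasible integer program in $n$ variables is refuted by a number of rounds of Gomory--Chv\'atal cuts that depends only on $n$. Their bound is $n^{O(n)}$. We show that the true worst case is $n^2$, up to logarithmic factors, both for Gomory--Chv\'atal cuts and for split cuts. Our method also applies to feasible programs. We prove that the split rank of every rational polytope is bounded by a polynomial in its encoding length, and that the Chv\'atal rank of a polyhedron with subdeterminants at most $\Delta$ is bounded by a polynomial in $n$ and $\Delta$.
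\end{abstract}

\section{Introduction}

In a \emph{cutting-plane proof}, one starts from a system of linear inequalities and repeatedly adds inequalities obtained from it by rounding. The \emph{Chv\'atal closure} $P^{(1)}$ of a rational polyhedron $P\subseteq\R^n$ consists of the points that satisfy $a\cdot x\le\lfloor\beta\rfloor$ whenever $a\in\Z^n$ and $a\cdot x\le\beta$ is valid for $P$. The iterated closures $P^{(t)}$ reach the integer hull $P_I=\conv(P\cap\Z^n)$ after finitely many rounds \cite{chvatal,schrijver}, and the number of rounds is the \emph{Chv\'atal rank} of $P$. The \emph{split closure} \cite{cks} is the smaller set
\[
P^{[1]}=\bigcap_{a\in\Z^n,\ \beta\in\Z}\conv\{x\in P: a\cdot x\le\beta\ \text{ or }\ a\cdot x\ge\beta+1\}.
\]
Its iterates $P^{[t]}$ define the \emph{split rank}, which is at most the Chv\'atal rank. We call a set \emph{lattice-free} if it contains no integer point, not even on its boundary.

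Two classical theorems say that integer infeasibility has certificates whose complexity depends on the dimension alone. The first, due to Doignon, Bell and Scarf \cite{doignon,bell,scarf}, concerns the number of inequalities: $2^n$ of them suffice, and this is sharp. Aliev, Bassett, De Loera and Louveaux \cite{abdl} extended it to systems with $k$ integer solutions (see also \cite{averkov,chz}). The second concerns the depth of the argument that leads from these inequalities to a contradiction \cite{cct}.

\medskip
\noindent{\bf Theorem (Cook, Coullard, Tur\'an)} {\em The largest Chv\'atal rank $R(n)$ of a lattice-free rational polyhedron in $\R^n$ is finite.}
\medskip

Their proof sweeps across the polyhedron in a flat direction and refutes the lattice hyperplanes one after another. It gives $R(n)\le n^{O(n)}$, and we know of no earlier bound of smaller order. Better flatness theorems cannot change this order, since the flatness constant grows at least linearly. Our main result is that $R(n)$ is polynomial.

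\begin{theorem}\label{main}
Every lattice-free rational polyhedron in $\R^n$ has Chv\'atal rank $O(n^2\log^{17}(2n))$.
\end{theorem}

The proof, given in Section \ref{upper}, does not sweep. We attach to the polyhedron a concave function whose range is nearly linear in $n$. We then show that a few rounds of cuts always raise its minimum by about $1/n$, up to logarithmic factors.

The exponent $2$ is optimal, even for split cuts. The construction is in Section \ref{lower}.

\begin{theorem}\label{low}
For all large $n$ there is a lattice-free rational polytope in $\R^n$ with split rank $\Omega(n^2/\log^2n)$. Hence the largest Chv\'atal rank and the largest split rank of a lattice-free rational polyhedron in $\R^n$ are both $n^{2+o(1)}$.
\end{theorem}

The best earlier lower bound known to us is $R(n)\ge n$ \cite{cch}. We do not determine the power of the logarithm. Note also that our theorems count rounds, and one round may use very many cuts.

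In Section \ref{cons} we turn to programs that have solutions. Here the Chv\'atal rank can be exponential in the encoding length, already in the plane \cite{chvatal}. In contrast, we prove that \emph{the split rank of every rational polytope is polynomial in its encoding length} (Theorem \ref{split}). For bounded mixed-integer programs, whose split rank can be infinite \cite{cks}, the same theorem shows that polynomially many rounds give the optimal value to a prescribed number of bits. Convergence in the limit was proved in \cite{om,dpw}, and polynomial convergence for two integer variables in \cite{bcdj}. We also replace the exponential bound of Cook, Gerards, Schrijver and Tardos \cite{cgst} on the Chv\'atal rank of a matrix by a polynomial in $n$ and its largest subdeterminant (Corollary \ref{delta}).

Polynomial rank bounds have mainly been known inside the cube $[0,1]^n$. There, a lattice-free polytope has Chv\'atal rank at most $n$ \cite{behs}, every polytope has Chv\'atal rank $O(n^2\log n)$ \cite{es}, and rank $\Omega(n^2)$ occurs for polytopes that contain integer points \cite{rs}. These upper bounds rest on the face structure of the cube. In its place we use the geometry of lattice-free bodies, namely the subspace flatness theorem conjectured by Kannan and Lov\'asz \cite{kl} and proved, with a polylogarithmic factor, by Reis and Rothvoss \cite{rr}.

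\section{A Polynomial Version of the Cook--Coullard--Tur\'an theorem}\label{upper}

In this section we prove Theorem \ref{main}. We first fix notation and list the results that we quote.

A \emph{lattice projection} is a linear map $\pi:\R^n\to\R^k$ with $\pi(\Z^n)=\Z^k$. In a translate of a rational subspace $E$, volume is normalized so that $E\cap\Z^n$ has determinant $1$. The \emph{width} of a linear form on a set is its maximum minus its minimum. The letter $g$ denotes a standard Gaussian vector, and $w(S)=\E\max_{y\in S}g\cdot y$. The letters $c,C,c_1,C_0,C_1$ denote positive absolute constants.

\begin{itemize}
\item[(F1)] \cite[Section 23.1]{schrijver} The Chv\'atal closure of a rational polyhedron $P$ is a rational polyhedron, and $F^{(t)}=P^{(t)}\cap F$ for every face $F$ of $P$.
\item[(F2)] \cite{rr} There is $\kappa=\kappa(n)=O(\log^3(2n))$, $\kappa\ge1$, such that every lattice-free convex body $K\subset\R^d$, $d\le n$, has a lattice projection $\pi$ onto some $\R^r$, $r\ge1$, with $\vol(\pi K)\le\kappa^r$.
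\item[(F3)] (Urysohn; Figiel, Tomczak-Jaegermann and Pisier; see \cite{agm}.) A convex body $K\subset\R^d$ satisfies $w(K)\ge c\,d\vol(K)^{1/d}$. There is a matrix $B$ of determinant $1$ with $w(BK)\le Cd\log(2d)\vol(K)^{1/d}$.
\item[(F4)] (Bourgain and Milman; Rogers and Shephard; see \cite{agm}.) Let $K\subset\R^d$ be a convex body. If $0$ is interior to $K$, then $\vol(K)\vol(K^\circ)\ge(c_1/d)^d$. Moreover $\vol(K-K)\le4^d\vol(K)$, and for every lattice projection $\pi$,
\[
\vol(K)\le\vol(\pi K)\cdot\max_p\vol(K\cap\pi^{-1}p)\le2^d\vol(K).
\]
\item[(F5)] A bounded random vector $Z\in\R^r$ of finite differential entropy $h$ can be coupled with $g$ so that $\E\,g\cdot Z\ge(2\pi e)^{-1/2}\,r\,e^{h/r}$. This is Talagrand's transport inequality \cite{talagrand}, applied to the multiple of $Z$ that has the same entropy as $g$.
\end{itemize}

\medskip
\noindent[{\em Proof of Theorem} \ref{main}]

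Let $P$ be a nonempty lattice-free rational polyhedron, and let $V$ be the span of its recession cone. Then $P+V$ is lattice-free, because any of its points can be moved into $P$ by an integer vector of that cone. So the lattice projection $\pi$ with kernel $V$ maps $P$ onto a lattice-free rational polytope. Since $\pi(P^{(t)})\subseteq(\pi P)^{(t)}$, we may assume that $P$ is a polytope. We fix a lattice-free convex body $K$ that contains $P$ in its interior.

\begin{definition}
An invertible $d\times d$ matrix $B$ is \emph{admissible} if every nonzero sublattice of $B\Z^d$ has determinant at least $1$. A compact convex set $S\subset\R^k$ is \emph{$\nu$-small} if each of its sections by a translate of a rational subspace of dimension $r\ge1$ has volume at most $(\nu/r)^r$.
\end{definition}

We need four lemmas. The first is a flatness theorem for the Gaussian width. The choice of an extremal sublattice in its proof, which we use twice more below, is the one behind the canonical filtration of a lattice, as in \cite{rr}.

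\begin{lemma}\label{block}
There is $L=O(\kappa\log^2(2n))$, $L\ge2$, with the following property. For every nonempty lattice-free compact convex set $S\subset\R^d$, $1\le d\le n$, there are a lattice projection $\pi$ onto some $\R^r$, $r\ge1$, and an admissible $B$ with $w(B\pi S)\le r(L-2)$.
\end{lemma}

\begin{proof}
Enlarge $S$ to a lattice-free convex body, and replace it by a projection as in (F2) of least dimension. Thus $\vol(S)\le\kappa^d$, while every lattice projection of dimension $1\le r<d$ has volume greater than $\kappa^r$. By (F3) there is $B_0$ of determinant $1$ with $w(B_0S)\le Cd\kappa\log(2n)$.

Put $\Lambda=B_0\Z^d$ and $\tau=1/(C_1\log(2n))$, with $C_1$ large. Choose a sublattice $\Lambda_0$ that minimizes $\det(\Lambda_0)\tau^{-\rank\Lambda_0}$, where the zero lattice has value $1$. It is primitive and differs from $\Lambda$. Project $\Lambda$ orthogonally along $\Lambda_0$ to a lattice $\Lambda_1$ of rank $r\ge1$. By minimality, every sublattice of $\Lambda_1$ of rank $i$ has determinant at least $\tau^i$, and $\det\Lambda_1=1/\det\Lambda_0\ge\tau^{-(d-r)}$.

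Suppose that $r<d/2$. Orthogonal projection does not increase $w$. So by (F3) the corresponding lattice projection of $S$ has volume at most
\[
\bigl(C\kappa\log(2n)\,d/r\bigr)^r\tau^{d-r}\le\kappa^r\bigl(4C\tau\log(2n)\bigr)^{d/2}\le\kappa^r,
\]
a contradiction. Hence $r\ge d/2$. The lattice $\tau^{-1}\Lambda_1$ has an admissible basis matrix, and the associated image of $S$ has Gaussian width at most $2Cr\kappa\log(2n)/\tau$. \qed
\end{proof}

The second lemma is the heart of the proof. It gives a concave function that can be nearly affine only on sets with a small lattice-free projection.

\begin{lemma}\label{potential}
For every lattice-free convex body $K\subset\R^n$ there is a concave function $\Phi:K\to[-nL,0]$ with the following property. For each interior point $x$ of $K$ and each $\eta>0$, there are a lattice projection $\pi$ and an affine function $T$ that factors through $\pi$, such that
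\begin{itemize}
\item[(a)] $T\ge\Phi$ on $K$, and $T(x)<\Phi(x)+\eta$;
\item[(b)] if $0<\delta\le1$ and $\Phi\ge T-\delta$ on a compact convex set $U\subseteq K$, then $\pi U$ is lattice-free and $9\sqrt{nL\delta}$-small.
\end{itemize}
\end{lemma}

\begin{proof}
A \emph{tower} consists of a lattice projection $\pi=(\pi_1,\dots,\pi_m)$ onto $\R^k=\R^{d_1}\times\dots\times\R^{d_m}$ and admissible matrices $B_1,\dots,B_m$ of sizes $d_1,\dots,d_m$. We allow $m=0$. For $p=(p_1,\dots,p_m)\in\pi K$ put $K_j(p)=\{y\in K:\pi_iy=p_i\text{ for }i<j\}$ and
\[
G_j(p)=\inf_{\xi\in\R^{d_j}}\ \E\max_{y\in K_j(p)}(\xi+g)\cdot B_j(\pi_jy-p_j),\qquad G=G_1+\dots+G_m .
\]
For fixed $\xi+g$ the maximum is nonnegative and concave in $p$. So $G_j$ is nonnegative and concave. The choice $\xi=0$ gives $G_j(p)\le w(B_j\pi_jK_j(p))$. Appending further blocks to the tower does not change $G_j(\pi y)$. Define
\[
\Phi(y)=\inf\{G(\pi y)-kL\},
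\]
where the infimum is over all towers. Then $\Phi$ is concave and $-nL\le\Phi\le0$.

Given $x$ and $\eta$, fix a tower whose value at $x$ is less than $\Phi(x)+\eta$. Let $T$ be an affine majorant of $G-kL$ on $\pi K$ with equality at the interior point $\pi x$. We regard $T$ as a function on $\R^k$ and also on $\R^n$. This gives (a). For $U$ as in (b) we have
\begin{equation}\label{sandwich}
T-\delta\le G-kL\le T\le\delta\quad\text{on }\pi U .
\end{equation}

Suppose that $y\in U$ and $\pi y\in\Z^k$. Since $K$ is lattice-free, $k<n$. Complete $\pi$ to a unimodular system of coordinates. In the remaining $n-k$ coordinates, the fiber $K\cap\pi^{-1}(\pi y)$ is lattice-free. Appending the block that Lemma \ref{block} provides for this fiber lowers the value of the tower at $y$ by at least $2$. Thus $\Phi(y)\le T(y)-2$, a contradiction. So $\pi U$ is lattice-free.

Now let $S$ be a section of $\pi U$ of positive volume, parallel to a rational subspace $E$ of dimension $r$. Let $Y=(Y_1,\dots,Y_m)$ be uniform on $S$, and consider the martingale $M_j=\E[Y\mid Y_1,\dots,Y_j]$. Let $\Lambda_j\subseteq\Z^{d_j}$ consist of the $j$-th blocks of those vectors of $E\cap\Z^k$ whose first $j-1$ blocks vanish, and put $r_j=\rank\Lambda_j$. Given $Y_1,\dots,Y_{j-1}$, the vector $Y_j$ has a density on a translate of the span of $\Lambda_j$. Let $h_j$ be its entropy when $\Lambda_j$ is given determinant $1$, with $h_j=0$ if $r_j=0$. The chain rule for entropy gives
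\begin{equation}\label{chain}
\sum_jr_j=r,\qquad\sum_j\E h_j=\log\vol(S).
\end{equation}
Put $u_j=(2\pi e)^{-1/2}r_je^{h_j/r_j}$, and $u_j=0$ if $r_j=0$.

Condition on $Y_1,\dots,Y_{j-1}$ and write $p=M_{j-1}$. Since $B_j$ is admissible, the Euclidean entropy of $B_jY_j$ in its affine span is at least $h_j$. By (F5) there is a standard Gaussian $g'$ with $\E\,g'\cdot B_jY_j\ge u_j$. Let $g''$ be a standard Gaussian independent of $(g',Y)$, and write $g=\alpha g'+\beta g''$, where $\alpha,\beta>0$ and $\alpha^2+\beta^2=1$. We have $K_j(M_j)=K_j(p)$ and $\E Y_j=p_j$. Hence, for every $\xi$,
\begin{align*}
\E\max_{y\in K_j(p)}(\xi+g)\cdot B_j(\pi_jy-p_j)
&=\alpha\,\E\,g'\cdot B_jY_j\\
&\quad+\beta\,\E\max_{y\in K_j(M_j)}\Bigl(\frac{\xi+\alpha g'}{\beta}+g''\Bigr)\cdot B_j(\pi_jy-Y_j)\\
&\ge\alpha u_j+\beta\,\E\,G_j(M_j).
\end{align*}
Optimizing over $\alpha,\beta$ gives $G_j(p)^2\ge u_j^2+(\E\,G_j(M_j))^2$. Therefore
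\[
u_j^2\le2\,G_j(M_{j-1})\,D_j,\qquad D_j:=G_j(M_{j-1})-\E[G_j(M_j)\mid Y_1,\dots,Y_{j-1}].
\]

We now remove the conditioning. By concavity, $\E\,G_j(M_i)$ is nonincreasing in $i$. Since $T$ is affine, \eqref{sandwich} yields
\[
\sum_j\E\,G_j(M_{j-1})\le G(\E Y)\le2nL,\qquad\sum_j\E D_j\le G(\E Y)-\E\,G(Y)\le\delta .
\]
By the Cauchy--Schwarz inequality, $\sum_j\E u_j\le2\sqrt{nL\delta}$. By \eqref{chain} and Jensen's inequality, $\sum_j\E u_j\ge(2\pi e)^{-1/2}r\vol(S)^{1/r}$. As $2\sqrt{2\pi e}<9$, this proves (b). \qed
\end{proof}

\begin{lemma}\label{small}
Let $S\subset\R^k$, $1\le k\le n$, be nonempty and $\nu$-small, and put $\rho=C_0\kappa\nu$ with $C_0=4096/c_1$.
\begin{itemize}
\item[(a)] For all $x\in S$ and $u\in\R^k$ there is $a\in\Z^k$ with $a\cdot(y-x)\ge u\cdot(y-x)-\rho$ for all $y\in S$.
\item[(b)] At least $k/2$ linearly independent integer forms have width at most $\rho$ on $S$.
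\item[(c)] The lattice of integer forms has a basis whose members have width at most $4k^2\rho$ on $S$.
\end{itemize}
\end{lemma}

\begin{proof}
A sufficiently small closed neighborhood of $S$ is $2\nu$-small. Indeed, subspaces $E$ with large $\det(E\cap\Z^k)$ satisfy the condition automatically, and the finitely many others do so by compactness. We replace $S$ by this neighborhood, so that $x$ is an interior point.

(a) Let $D=(x-S)^\circ$. A lattice projection of the space of forms is the restriction to a rational subspace $E$, say of dimension $r$. It maps $D$ onto the polar of $(x-S)\cap E$, which has volume at least $(c_1/2\nu)^r$ by (F4). By (F2), $u+\rho D$ contains an integer point $a$.

For (b) and (c) we use the following consequence of connectedness: if the lattice translates of a symmetric convex body $D'$ cover the space, then the lattice points of $2D'$ generate the lattice.

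(c) Apply (a) at the centroid $x$ of $S$. Since $x-S\subseteq k(S-x)$, the form $a-u$ has width at most $(k+1)\rho$. So the integer forms of width at most $2(k+1)\rho$ span $\R^k$. The usual passage from $k$ independent lattice vectors to a basis loses at most a factor $k$.

(b) Let $D=(S-S)^\circ$ be the set of forms of width at most $1$, and put $\tau=1024\nu/c_1$. Choose a rational subspace $W$ of forms that maximizes $\tau^{\dim W}\vol(D\cap W)$. Central sections of a symmetric body are the largest. So (F4) and maximality show that every $r$-dimensional lattice projection of $D\cap W$ has volume at least $\tau^{-r}$. By (F2), the lattice translates of $2\kappa\tau(D\cap W)$ cover $W$. Hence $W$ is spanned by integer forms of width at most $4\kappa\tau=\rho$.

Suppose that $E=W^\perp$ has dimension $r>k/2$, and let $\pi$ be the lattice projection with kernel $E$. By (F4),
\[
\vol((S-S)\cap E)\le\frac{2^k\vol(S-S)}{\vol(\pi(S-S))}\le\frac{8^k\vol(S)}{\vol(\pi S)}\le\Bigl(\frac{128\nu}{r}\Bigr)^r .
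\]
Thus the projection of $D$ along $W$ has volume at least $(c_1/128\nu)^r$. Using (F4) again, $\vol(D)\ge(c_1/512\nu)^r\vol(D\cap W)>\tau^{-r}\vol(D\cap W)$. This contradicts the choice of $W$. \qed
\end{proof}

\begin{lemma}\label{quick}
Let $F\subset\R^n$ be a rational polytope and $\pi$ a lattice projection onto $\R^k$, $k\ge1$. If $\pi F$ is lattice-free and $\nu$-small with $C_0\kappa\nu<1$, then $F$ has Chv\'atal rank at most $\lfloor\log_2k\rfloor+2$.
\end{lemma}

\begin{proof}
We use induction on $k$ and may assume that $F^{(1)}\ne\emptyset$. An integer form of width less than $1$ on $F$ is constant on $F^{(1)}$. By Lemma \ref{small}(b), after a unimodular change of coordinates in $\R^k$, at least $k/2$ coordinates of $\pi$ are constant on $F^{(1)}$. If one of these constants is not an integer, then $F^{(2)}=\emptyset$. Otherwise at least one coordinate remains, since $\pi F$ is lattice-free. The image of $F^{(1)}$ under the at most $k/2$ remaining coordinates is again lattice-free and $\nu$-small, so the induction hypothesis applies. \qed
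\end{proof}

We return to the proof of Theorem \ref{main}. Take $\Phi$ from Lemma \ref{potential}, and define $\delta$ by $9C_0\kappa\sqrt{nL\delta}=1/4$.

\begin{claim}
Let $Q=P^{(t)}$ and $s=\lfloor\log_2n\rfloor+4$. If $\Phi\ge\lambda$ on $Q$, then $\Phi\ge\lambda+\delta/4$ on $Q^{(s)}$.
\end{claim}

\noindent\textit{Proof of Claim.} Let $x\in Q$ with $\Phi(x)<\lambda+\delta/4$. We show that $x\notin Q^{(s)}$. Take $\pi$ and $T$ from Lemma \ref{potential} with $\eta=\delta/4$. Then $T\ge\lambda$ on $Q$ and $T(x)<\lambda+\delta/2$. On the cap
\[
U=\{y\in Q:T(y)\le\lambda+\delta\}
\]
we have $\Phi\ge T-\delta$. So $\pi U$ is lattice-free, and Lemma \ref{small} applies to it with $\rho=1/4$. Part (a), pulled back by $\pi$, gives $a\in\Z^n$ with
\[
a\cdot(y-x)\ge\frac{T(y)-T(x)}{\delta}-\frac14\qquad\text{for all }y\in U.
\]
The right-hand side exceeds $-1$ on $U$, and it is positive where $T(y)=\lambda+\delta$. Every segment from $x$ to a point of $Q\setminus U$ crosses this hyperplane. Hence $a\cdot y>a\cdot x$ on $Q\setminus U$, and $a\cdot y>a\cdot x-1$ on all of $Q$.

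Put $\beta=\lfloor a\cdot x\rfloor$. Then $a\cdot y\ge\beta$ is valid for $Q^{(1)}$, and the face $\{y\in Q^{(1)}:a\cdot y=\beta\}$ is contained in $U$. By Lemma \ref{quick} and (F1), the polytope $Q^{(s-1)}$ misses this face. So $a\cdot y\ge\beta+1$ is valid for $Q^{(s)}$, and $x$ violates this inequality. \qed

\medskip
Since $-nL\le\Phi\le0$, the closure is empty after $\lfloor4nL/\delta\rfloor+1$ applications of the Claim. The number of rounds is
\[
O(\kappa^2L^2n^2\log(2n))=O(\kappa^4n^2\log^5(2n))=O(n^2\log^{17}(2n)).
\]
This proves Theorem \ref{main}. \qed

\medskip
The bound $\kappa=O(\log^{3/2}(2n))$ from the recent preprint \cite{lrr} lowers the exponent $17$ to $11$. Theorem \ref{main} also holds for lattice-free compact convex sets, since each of them lies in a lattice-free rational polytope.

\section{Lower Bound Construction}\label{lower}

In this section we prove Theorem \ref{low}. The example is a Euclidean ball together with a generic lattice. As in \cite{cch}, we show that a point survives one more round by surrounding it with points that have survived so far. We move mostly at right angles to the radius, so that a step of length about $n^{-1/2}$ increases the squared norm by only about $1/n$. Short forms that are nearly parallel to the radius cannot be rounded by such steps. They span a space of logarithmic dimension, and we keep them integral.

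We quote two results. First, for all large $n$ there is a lattice $\mathcal L\subset\R^n$ of determinant $1$ in which every sublattice of rank $j<n$ has determinant at least $(n/C)^{j(n-j)/2n}$ \cite{sw}. Second, if the nonzero vectors of a Euclidean lattice of rank $j$ have length at least $\lambda$, then its dual lattice has covering radius at most $j/(2\lambda)$ \cite{banaszczyk}.

Put $J=\lfloor\log_2n\rfloor$. By the first result there is $\lambda=c\sqrt n\le\sqrt n$ such that
\begin{equation}\label{generic}
\det M\ge(2\lambda)^{\rank M}\quad\text{for every sublattice }M\subset\mathcal L\text{ of rank at most }J+1 .
\end{equation}
The ball $\mathcal B=\{x:|x|^2\le n/20\}$ has volume less than $1$, so it misses some translate $p+\mathcal L^*$ of the dual lattice. We identify $p+\mathcal L^*$ with $\Z^n$. The integer forms are then the vectors $a\in\mathcal L$, and we say that $a$ is \emph{integral at} $x$ if $a\cdot(x-p)\in\Z$. Let $P$ be any lattice-free rational polytope that contains $\mathcal B$.

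Put $h=(J+1)^2/\lambda^2\ge1/n$. For $x\in\mathcal B$ define a Euclidean norm by
\[
\|v\|_x^2=|v|^2+(x\cdot v)^2/h .
\]
We measure forms in the dual norm, and write $\det_x$ for the resulting determinants. Let $M(x)$ minimize $\det_x(M)\lambda^{-\rank M}$ among the sublattices $M\subset\mathcal L$ of rank at most $J+1$. It is primitive, and $M(0)=0$ by \eqref{generic}.

\begin{lemma}\label{rankM}
The lattice $M(x)$ has rank at most $J$. Every $a\in\mathcal L\setminus M(x)$ has distance at least $\lambda$ from the span of $M(x)$ in the norm dual to $\|\cdot\|_x$.
\end{lemma}

\begin{proof}
The dual norm arises from $|\cdot|$ by contracting one direction by the factor $(1+|x|^2/h)^{1/2}\le n$. So $\det_xM\ge\det(M)/n$. Comparing $M(x)$ with the zero lattice and using \eqref{generic}, we get $2^{\rank M(x)}\le n$. Hence $M(x)+\Z a$ also takes part in the minimization, which gives the second assertion. \qed
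\end{proof}

\begin{definition}
A point $x$ is \emph{$t$-good} if $|x|^2\le n/20-5ht$ and there is $x_0\in\mathcal B$ such that $|x-x_0|\le\sqrt h$ and all forms of $M(x_0)$ are integral at $x$.
\end{definition}

\begin{lemma}\label{good}
Every $t$-good point lies in $P^{[t]}$.
\end{lemma}

\begin{proof}
This is clear for $t=0$. Let $t\ge1$, let $x$ and $x_0$ be as in the definition, and fix $a\in\mathcal L$. By induction, it suffices to write $x$ as a convex combination of $(t-1)$-good points at which $a$ is integral.

Put $M=M(x_0)$ and $M^+=M+M(x)+\Z a$. Let $V$ be the subspace on which $M$ vanishes, equipped with the norm $\|\cdot\|_{x_0}$. By Lemma \ref{rankM}, the restrictions of the forms of $M^+$ to $V$ form a lattice of rank at most $J+1$ whose nonzero vectors have norm at least $\lambda$. Let
\[
Z=\{v\in V:\text{ all forms of }M^+\text{ are integral at }x+v\}.
\]
A basis of $M$ extends to a basis of $M^+$, and the forms of $M$ are integral on $x+V$. So $Z$ is a translate of the dual of the restricted lattice plus the orthogonal complement of its span. Consequently every point of $V$ is within $\mu=(J+1)/(2\lambda)=\sqrt h/2$ of $Z$.

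For each unit vector $u\in V$, a point of $Z$ within $\mu$ of $\mu u$ has norm at most $\sqrt h$ and a nonnegative inner product with $u$. Hence $0$ lies in the convex hull of the compact set $\{v\in Z:\|v\|_{x_0}\le\sqrt h\}$. Each $v$ in this set satisfies $|v|\le\sqrt h$ and $|x_0\cdot v|\le h$. Therefore
\[
|x+v|^2=|x|^2+2x_0\cdot v+2(x-x_0)\cdot v+|v|^2\le|x|^2+5h .
\]
The form $a$ and all forms of $M(x)$ are integral at $x+v$. So $x+v$ is $(t-1)$-good, with $x$ in the role of $x_0$. \qed
\end{proof}

Since $M(0)=0$, the center of $\mathcal B$ is $t$-good for all $t\le n/(100h)$. As $h=O(\log^2n/n)$, Lemma \ref{good} proves Theorem \ref{low}. \qed

\section{Consequences and variations of Theorem \ref{main}}\label{cons}

We now consider programs that have solutions. For a polytope in $\R^n\times\R^m$, the \emph{mixed-integer points} are those in $\Z^n\times\R^m$, and the split closure uses only integer forms in the first $n$ coordinates.

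\begin{theorem}\label{split}
\begin{itemize}
\item[(a)] Let $P\subset\R^n\times\R^m$ be a rational polytope that contains a mixed-integer point, and let $f$ be a rational linear function. Let $s$ be their total encoding length, and let $f^*$ be the maximum of $f$ over the mixed-integer points of $P$. For every integer $\ell\ge1$ there is $t\le(s+\ell)^{O(1)}$ such that $f\le f^*+2^{-\ell}$ on $P^{[t]}$.
\item[(b)] A rational polytope in $\R^n$ of encoding length $s$ has split rank at most $s^{O(1)}$.
\end{itemize}
\end{theorem}

The exponents are absolute constants. The dependence on $s$ in (b) cannot be dropped, even for $n=3$ \cite{cddf}.

\begin{proof}
Part (b) follows from (a). If $P_I$ is empty, use Theorem \ref{main}. Otherwise $P_I$ is described by integer inequalities of size $s^{O(1)}$ \cite[Chapter 17]{schrijver}. Apply (a) to each of them with $\ell=1$, and round down in one further round.

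For (a), let $Q_0$ be an iterated split closure of $P$ with gap $\gamma=\max_{Q_0}f-f^*\ge2^{-\ell}$. The initial gap is at most $2^{s^{O(1)}}$. So it suffices to show that $(s+\ell)^{O(1)}$ further rounds reduce the gap to $\gamma/\sqrt2$. Put $z=(f-f^*)/\gamma$, so that $z\le1$ on $Q_0$. Below, $p$ and $q$ are points of $\R^{n+m}$, and $x$ and $y$ are their respective projections to $\R^n$.

Let $K_0$ be the projection of $P\cap\{f\ge f^*+2^{-\ell-2}\}$ to $\R^n$. It is lattice-free and is described by integer inequalities of size $(s+\ell)^{O(1)}$. Hence $K=K_0+2\varepsilon B_2$ is lattice-free, where $B_2$ is the unit ball, for some $\varepsilon<1$ with $\log(1/\varepsilon)\le(s+\ell)^{O(1)}$. Take $\Phi$ from Lemma \ref{potential}. By concavity it is $(nL/\varepsilon)$-Lipschitz on $K_0+\varepsilon B_2$.

For $0\le\theta\le3nL$ put $\lambda_\theta(z)=4nL(z^2-1)-nL+\theta$. For a closure $Q\subseteq Q_0$, consider the condition
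\[
(I_\theta)\qquad\Phi(y)\ge\lambda_\theta(z(q))\quad\text{for all }q\in Q\text{ with }z(q)\ge1/4 .
\]
Condition $(I_0)$ holds for $Q_0$, and $(I_{3nL})$ implies $z\le1/\sqrt2$ on $Q$. For $0<\delta<1$ set
\[
\varepsilon_1=\frac{\varepsilon\delta}{4nL},\quad\varepsilon_2=\Bigl(\frac{\varepsilon_1}{\sqrt n}\Bigr)^n,\quad H=\Bigl\lfloor\log_2\frac1{\varepsilon_2}\Bigr\rfloor+1,\quad\omega=36\,C_0\kappa n^3\sqrt{nL\delta}.
\]
Since $H$ depends only logarithmically on $\delta$, we can choose $\delta\ge(s+\ell)^{-O(1)}$ with $24n\omega H\le1$. We show that $H$ rounds lead from $(I_\theta)$ to $(I_{\theta'})$, where $\theta'=\min(\theta+\delta/32,\,3nL)$. This will complete the proof.

Let $Q$ satisfy $(I_\theta)$, and let $p\in Q$ violate $(I_{\theta'})$. Since $\Phi\ge-nL$, we have $z(p)>1/2$. Take $\pi$ and $T$ from Lemma \ref{potential} at $x$ with $\eta=\delta/32$. Define the affine function
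\[
d(q)=T(y)-\lambda_\theta(z(p))-8nL\,z(p)\,(z(q)-z(p)).
\]
Then $d(p)\le\delta/16$, and by $(I_\theta)$
\begin{equation}\label{depth}
d(q)\ge T(y)-\Phi(y)+4nL\,(z(q)-z(p))^2\quad\text{if }q\in Q\text{ and }z(q)\ge1/4 .
\end{equation}
So the convex set $U=\{q\in Q:d(q)\le\delta/2\}$ contains $p$ but no point with $z=1/4$. It therefore lies in $\{z>1/4\}$, and $d\ge0$ on all of $Q$.

Let $X$ be the projection of $U$ to $\R^n$. By \eqref{depth}, $\Phi\ge T-\delta/2$ on $X$. The function $T$ is $(nL/\varepsilon)$-Lipschitz, since $T(x)\le1$ and $T\ge-nL$ on $x+2\varepsilon B_2$. Hence $\Phi\ge T-\delta$ on $X+\varepsilon_1B_2$. By Lemmas \ref{potential} and \ref{small}(c), after a unimodular change of coordinates in $\R^k$, the set $\pi(X+\varepsilon_1B_2)$ is lattice-free and has $\ell_1$-diameter at most $\omega\le1$. In particular the rows of $\pi$ have length at most $1/\varepsilon_1$. As $\det(\pi\pi^T)\ge1$, the set $\pi(\varepsilon_1B_2)$ contains a ball of radius $\varepsilon_2$. So $\pi X$ has distance at least $\varepsilon_2$ from $\Z^k$.

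Put $D=1+4d/\delta$. Then $D\ge1$ on $Q$, $D(p)\le5/4$, and $U=\{q\in Q:D(q)\le3\}$. For $q\in Q$ the point $p+(q-p)/D(q)$ lies in $U$. Thus
\begin{equation}\label{cone}
\|\pi y-\pi x\|_1\le\omega D(q)\quad\text{for all }q\in Q .
\end{equation}
Suppose that some coordinate of $\pi x$ has distance more than $2\omega$ from $\Z$. By \eqref{cone}, $D\ge2$ on both sides of the corresponding split, and one round removes $p$.

Otherwise there is $u\in\Z^k$ with $\|\pi y-u\|_1\le3n\omega D(q)$ on $Q$. The image of $Q$ under $q\mapsto(\pi y-u,D(q))$ has distance at least $\varepsilon_2$ from the ray $\{0\}\times(-\infty,2]$. By separation, there is a unit vector $(v,\sigma)$ with $\sigma\ge0$ and $v\cdot(\pi y-u)+\sigma D(q)\ge2\sigma+\varepsilon_2$ on $Q$. Dividing by the right-hand side, we find that
\begin{equation}\label{mir}
a\cdot(\pi y-u)+\alpha D(q)\ge1
\end{equation}
is valid for $Q$, with $\alpha=1/2$ and $\|a\|_\infty\le1/\varepsilon_2$.

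We now halve $a$ repeatedly by mixed-integer rounding \cite{nw}. Suppose that \eqref{mir} is valid for some closure of $Q$. Round the entries of $a/2$ toward zero to get $a'\in\Z^k$. Put $\alpha'=\alpha+6n\omega$ and $A=a'\cdot(\pi y-u)$. Then $2A+\alpha'D\ge1$ on this closure. It follows that $A+\alpha'D\ge1$ both where $A\le0$ and where $A\ge1$. So \eqref{mir} holds for the next closure with $a',\alpha'$ in place of $a,\alpha$. After $H$ rounds we have $a=0$ and $\alpha\le1/2+6n\omega H\le3/4$. Then $D\ge4/3$ is valid, and $p$ has been removed. \qed
\end{proof}

For Gomory--Chv\'atal cuts, the magnitude of the data takes the place of its encoding length.

\begin{corollary}\label{delta}
\begin{itemize}
\item[(a)] Let $A$ be an integer matrix whose subdeterminants are at most $\Delta\ge1$ in absolute value, and let $b$ be an integer vector. Then $\{x\in\R^n:Ax\le b\}$ has Chv\'atal rank $O(R(n)\,n^4\Delta^2\log(2n\Delta))$.
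\item[(b)] For every integer $N\ge1$, a rational polytope in $[0,N]^n$ has Chv\'atal rank $O(R(n)\,n^2N\log(2nN))$.
\end{itemize}
\end{corollary}

\begin{proof}
Call the polyhedron $P$. We may assume that $P_I\ne\emptyset$. We use the following observation from \cite{cct}. Let $a\in\Z^n$ and $\Gamma\ge1$. If $a\cdot y\le\beta$ is valid for $P_I$ and $a\cdot y\le\beta+\Gamma$ is valid for $P^{(t)}$, then $a\cdot y\le\beta$ is valid after $O(\Gamma R(n))$ further rounds. Indeed, the faces at integer levels above $\beta$ are lattice-free, and by (F1) each level is passed in $R(n)+1$ rounds. As in \cite{es}, we combine this with scaling.

(a) We quote two facts from \cite{cgst} (see \cite[Theorems 17.2 and 17.4]{schrijver}). Each integer maximizer of a linear function over $P_I$ is within $\ell_\infty$-distance $n\Delta$ of a maximizer over $P$. Also, $P_I$ is described by an integer matrix with entries at most $n^{2n}\Delta^n$ in absolute value.

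Let $d(x)$ be the $\ell_\infty$-distance from $x$ to $P_I$. By the first fact and separation, $d\le n\Delta$ on $P$. Suppose that $d\le D$ on $P^{(t)}$, and let $x\in P^{(t)}$ be a rational point with $d(x)>D/2$. Choose $u$ with $\|u\|_1=1$ and $u\cdot x=\mu+d(x)$, where $\mu=\max_{y\in P_I}u\cdot y$. A point of $P_I$ nearest to $x$ is a convex combination of integer maximizers of $u$. So some maximizer of $u$ over $P$ is within $2n\Delta$ of $x$. By linear programming duality, $u=\sum_j\lambda_jA_j$ with $\lambda_j\ge0$, where the sum is over at most $n$ rows that are tight at this maximizer. Their slacks at $x$ are at most $\sigma=2n^2\Delta^2$.

Put $M=2n\sigma/D$ and $\epsilon_j=\lceil M\lambda_j\rceil-M\lambda_j$, and let
\[
a=Mu+\sum_j\epsilon_jA_j\in\Z^n,\qquad\beta=M\mu+\sum_j\epsilon_jb_j .
\]
Then $a\cdot y\le\beta$ on $P_I$ and $a\cdot y\le\beta+2n\sigma$ on $P^{(t)}$, while $a\cdot x\ge\beta+Md(x)-n\sigma>\beta$. So $O(n\sigma R(n))$ rounds remove every such $x$, and thereby halve $D$. After $O(n\log(2n\Delta))$ halvings, $D<1/(n^{2n+1}\Delta^n)$. By the second fact, one more round yields $P_I$.

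(b) Argue in the same way with $a=\lceil Mu\rceil$, using the inequalities $y_j\le N$ in place of the rows $A_j$. Now $\sigma=N$ and $d\le N$ on $P$. By Cramer's rule, $P_I$ is described by an integer matrix with entries at most $(2nN)^{O(n)}$. \qed
\end{proof}

The triangle with vertices $(0,0)$, $(0,1)$ and $(N,1/2)$ has Chv\'atal rank at least $N$ \cite{chvatal,schrijver}, and it has a description with $\Delta=4N$. So the bounds in Corollary \ref{delta} must grow at least linearly in $\Delta$ and in $N$.

\end{document}
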